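\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfa}{{\sf a}}
\newcommand{\sfb}{{\sf b}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SSS}{\mathcal{S}}
\DeclareMathOperator{\diam}{diam}
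\DeclareMathOperator{\dist}{dist}

\title{Density one does not imply flatness for sets in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the Gromov-Hausdorff flatness of a metric space with the Hausdorff measure of its balls. By theorems of Besicovitch, Marstrand and Mattila, a subset of $\rr^d$ of finite $\HH^n$-measure is rectifiable if its density is one almost everywhere. For $n=1$ the same holds in every metric space, and it has long been conjectured that this is so for all $n$.

We disprove the conjecture in every dimension $n\ge 2$. We exhibit a closed subset of $\ell^1$ in which every ball has exactly the same Hausdorff measure as a ball of $\rr^n$, but which is purely unrectifiable and uniformly far from flat at all points and scales. We also show that density one does not force the dimension to be an integer.

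Both results come from a sharp isodiametric inequality in the product of a line with a weighted Hamming cube. Neither phenomenon can occur in a uniformly convex Banach space.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

This note concerns two ways of saying that a metric space $X$ resembles an $n$-dimensional linear space near a point. The first uses distances. Given $n\in\nn$, $x\in X$ and $r>0$, put
\begin{align*}
\sfa(x,r)&\coloneqq r^{-1}\inf_V\ \sfd_{GH}\big(B_r(x),B^V_r(0)\big),\\
\sfb(x,r)&\coloneqq r^{-1}\inf_V\ \inf\{\delta : \text{there is a $\delta$-isometry } f:B_r(x)\to V\}.
\end{align*}
Here $V$ ranges over the $n$-dimensional normed spaces, balls are closed, and a $\delta$-isometry is a map that changes every distance by less than $\delta$. One always has $\sfb\le 2\sfa$. With $V$ Euclidean, these are the intrinsic numbers that Violo \cite{violo} compared with those of Reifenberg and Jones. Allowing all norms, as in \cite{BHS,FV}, only makes them smaller.

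The second way uses volume. Let
\[
\HH^s_\delta(E)\coloneqq\inf\Big\{\sum_i(\diam A_i)^s : E\subset\bigcup_iA_i,\ \diam A_i\le\delta\Big\},\qquad \HH^s\coloneqq\lim_{\delta\to0}\HH^s_\delta .
\]
With this normalization a ball of radius $r$ in any $n$-dimensional normed space has $\HH^n$-measure $(2r)^n$. We say that $E$ has \emph{density one} at $x$ if
\[
\theta^s_E(x,r)\coloneqq\frac{\HH^s(E\cap B_r(x))}{(2r)^s}\longrightarrow 1\quad\text{as }r\to0 .
\]
A set is \emph{$n$-rectifiable} if it is covered, up to an $\HH^n$-null set, by countably many Lipschitz images of subsets of $\rr^n$. It is \emph{purely $n$-unrectifiable} if it meets every such image in an $\HH^n$-null set. Kirchheim \cite{kirchheim} proved that rectifiable sets of finite measure in metric spaces have density one almost everywhere. The converse is the following well known problem.

\begin{question}\label{q}
Let $E$ be a Borel subset of a complete metric space with $0<\HH^s(E)<\infty$, and suppose that $E$ has density one at $\HH^s$-a.e.\ point. Must $s$ be an integer? If it is, must $E$ be $s$-rectifiable?
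\end{question}

In $\rr^d$ both answers are positive, by the work of Besicovitch, Marstrand and Mattila \cite{bes,mar61,mar64,mat75}. For $s=1$ rectifiability holds in every metric space, by Preiss and Ti\v ser \cite{PT}. A positive answer in general is a long-standing conjecture (see \cite{JM} and the survey \cite{survey}). We show that both answers are negative.

The example is short to describe. Let $\SSS$ be the set of sequences $y\in\{0,1\}^{\zz}$ such that $y_i=0$ for all sufficiently negative $i$, with the distance
\[
\sfd(y,y')\coloneqq\sum_{i\in\zz}2^{-i}|y_i-y'_i| .
\]
This totally disconnected space appears in Bate's classification of $1$-uniform spaces \cite{bate1}. Its density is $1/2$, because it has arbitrarily small balls whose diameter equals their radius. The point of this note is that the defect disappears completely after taking the product with a line.

\begin{theoremx}\label{thm:A}
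Let $n\ge2$ and let $X_n\coloneqq\rr\times\SSS^{n-1}$, with the sum of the distances of the factors. Then $X_n$ is isometric to a closed subset of $\ell^1$ and has the following properties.
\begin{enumerate}
\item[\rm(i)] For every $x\in X_n$ and every $r>0$,
\[
\HH^n(B_r(x))=\HH^n_\infty(B_r(x))=(2r)^n .
\]
\item[\rm(ii)] $X_n$ is purely $k$-unrectifiable for every $k\ge2$, and in particular for $k=n$.
\item[\rm(iii)] There is $c(n)>0$ such that $2\sfa(x,r)\ge\sfb(x,r)\ge c(n)$ for every $x\in X_n$ and $r>0$.
\end{enumerate}
\end{theoremx}

To get a set of finite measure, let $\SSS_0\coloneqq\{y\in\SSS: y_i=0\text{ for }i\le0\}$, which is compact and open in $\SSS$. Then $[0,1]\times\SSS_0^{n-1}$ is compact and purely $n$-unrectifiable, and it has density one at every point of $(0,1)\times\SSS_0^{n-1}$. For $n=2$ this is a familiar set with an unfamiliar distance. Indeed $y\mapsto3\sum_{j\ge1}4^{-j}(y_{2j-1},y_{2j})$ is a biLipschitz map of $\SSS_0$ onto the four-corner Cantor set.

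The example also has a consequence for the space $\ell^1_d=(\rr^d,\|\cdot\|_1)$.

\begin{cor}\label{cor}
Let $n,m\ge2$ and $d=(n-1)m+1$. There is a non-empty, closed, purely $n$-unrectifiable set $E\subset\ell^1_d$ of locally finite $\HH^n$-measure such that
\[
\theta^n_E(x,r)\ge(1-2^{1-m})^n\quad\text{for every $x\in E$ and $r>0$.}
\]
\end{cor}

Thus for $n\ge2$ no threshold smaller than one on the lower density guarantees rectifiability in all finite-dimensional normed spaces. For $n=1$, in contrast, the threshold $3/4$ works in every metric space \cite{PT}. Already in $\ell^1_4$ the corollary gives a purely $2$-unrectifiable set with lower density at least $9/16>1/2$.

\bigskip
\begin{center}{\bf Non-integer dimensions}\end{center}

Snowflaking $\rr^n$ produces spaces of non-integer dimension in which the density exists, but in those spaces it is less than one. Our second result shows that the value one can also occur.

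\begin{theoremx}\label{thm:B}
For every real number $s\ge9$ there is a proper metric space $X$ such that
\[
\HH^s(B_r(x))=(2r)^s\quad\text{for every $x\in X$ and $r>0$.}
\]
It is isometric to a closed subset of a Banach space isomorphic to $\ell^1$.
\end{theoremx}

Theorems \ref{thm:A} and \ref{thm:B} both follow from an isodiametric inequality, Theorem \ref{thm:precise}. To the best of our knowledge these three statements are new.

\bigskip
\begin{center}{\bf A converse in uniformly convex spaces}\end{center}

The examples depend on the flat faces of the unit ball of $\ell^1$. In the last section we check that some such feature is necessary.

\begin{theoremx}\label{thm:C}
Question \ref{q} has a positive answer for subsets of a uniformly convex Banach space.
\end{theoremx}

So, for $1\le p<\infty$, density one implies rectifiability in $\ell^p$ exactly when $p>1$. The proof of Theorem \ref{thm:C} combines the reflection argument of Marstrand and Mattila \cite{mar61,mat75} with a theorem of Bate, and we claim no novelty for its method. See \cite{wilson} for finite-dimensional strictly convex spaces and \cite{survey} for Chleb\'ik's work in Hilbert space.

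\bigskip
\begin{center}{\bf Motivations and relation to earlier work}\end{center}

One aim of \cite{violo} is to understand how flatness and rectifiability theorems pass from $\rr^d$ to metric spaces. For theorems whose hypotheses involve distances, this passage has been successful. Cheeger and Colding \cite{CC} proved an intrinsic Reifenberg theorem (see also \cite{GV}). Bate, Hyde and Schul \cite{BHS} characterized uniform rectifiability through Gromov-Hausdorff flatness. Bate extended the rectifiability criterion of Marstrand and Mattila, and we shall use the following special case of his result.

\begin{theorem}[\cite{bate}]\label{thm:bate}
Let $K$ be a compact metric space with $\HH^n(K)<\infty$. Suppose that for $\HH^n$-a.e.\ $x\in K$ we have $\liminf_{r\to0}\theta^n_K(x,r)>0$ and $\lim_{r\to0}\sfa(x,r)=0$. Then $K$ is $n$-rectifiable.
\end{theorem}

In applications, however, flatness is often deduced from information on volume. This is the case for Reifenberg's area minimizers and for the Ricci limit spaces of \cite{CC}. In $\rr^d$, density one alone yields flatness at almost every point, with no minimality or curvature assumption. By Theorem \ref{thm:bate}, this was the only missing step towards a positive answer to Question \ref{q}. Theorem \ref{thm:A} shows that the step fails even when the volume information is exact at every point and scale.

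The same goes for quantitative criteria. Azzam and Hyde \cite{AH} proved that an Ahlfors regular subset of $\rr^d$ is uniformly rectifiable if, outside a Carleson set of locations and scales, the Hausdorff content of its balls is not much less than $(2r)^n$. In $X_n$ there are no exceptional balls at all. Their theorem therefore has no metric analogue for $n\ge2$.

Earlier positive results on Question \ref{q} assume some ambient structure. Lorent \cite{lorent} treated locally $2$-uniform measures in $\ell^\infty_3$, and Julia and Merlo \cite{JM} proved the conjecture in homogeneous groups with a smooth-box norm. In the other direction, Rigot \cite{rigot} used the link between density and the isodiametric problem to find purely unrectifiable Carnot groups with density greater than $1/2$. We use the same link. Our combinatorial tools are the compressions from Kleitman's diametric theorem \cite{kleitman} and a matching lemma of Erd\H os, Herzog and Sch\"onheim \cite{EHS}.

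We do not know whether there are counterexamples to Question \ref{q} inside a finite-dimensional normed space, or with non-integer $s\in(1,9)$.

\section{Preliminary results}

All spaces in this section are proper and all measures are Radon. We write $\LL^k$ for Lebesgue measure and $\omega_k$ for the Lebesgue measure of the Euclidean unit ball of $\rr^k$.

\begin{definition}
A space $(X,\sfd,\mu)$ is \emph{isodiametric with profile $P$} if, for every $r\ge0$,
\begin{itemize}
\item $\mu(B_r(x))=P(r)$ for every $x\in X$;
\item $\mu(A)\le P(r)$ for every compact $A\subset X$ with $\diam A\le2r$.
\end{itemize}
\end{definition}

The first lemma is standard and explains why this notion is relevant.

\begin{lemma}\label{lem:hausdorff}
Let $(X,\sfd,\mu)$ be isodiametric with profile $P(r)=cr^s$, where $c,s>0$. Then $\HH^s=\HH^s_\infty=2^sc^{-1}\mu$ on Borel sets. In particular $\HH^s(B_r(x))=\HH^s_\infty(B_r(x))=(2r)^s$.
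\end{lemma}

\begin{proof}
After multiplying $\mu$ by a constant we may assume $c=2^s$. Then $\mu(\overline A)\le(\diam A)^s$ for every bounded set $A$, and hence $\mu\le\HH^s_\infty\le\HH^s$.

Let $U$ be open. The $5r$-covering lemma gives $\HH^s(U)\le5^s\mu(U)$, so by outer regularity $\mu$-null sets are $\HH^s$-null. Since $\mu$ is doubling, Vitali's theorem \cite[Theorem 1.6]{heinonen} provides disjoint balls $B_{r_i}(x_i)\subset U$ with $2r_i<\delta$ that cover $\mu$-almost all of $U$. Therefore
\[
\HH^s_\delta(U)\le\sum_i(2r_i)^s=\mu(U).
\]
Letting $\delta\to0$ and using outer regularity again, we get $\HH^s\le\mu$.
\end{proof}

The next lemma, a form of Schwarz symmetrization, is needed only for Theorem \ref{thm:B}. Recall that a norm on $\rr^2$ which is even in each coordinate is non-decreasing in each coordinate on $[0,\infty)^2$.

\begin{lemma}\label{lem:product}
Let $(Z,\sfd,\mu)$ be isodiametric and let $N$ be a norm on $\rr^2$ that is even in each coordinate. Then $\rr^k\times Z$ is isodiametric for the distance $N(|v-v'|,\sfd(z,z'))$ and the measure $\LL^k\otimes\mu$.
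\end{lemma}

\begin{proof}
Fix $r\ge 0$ and $z_0\in Z$. For $a\ge0$ let $D_a\coloneqq\{z:N(a,\sfd(z,z_0))\le r\}$. This set is either empty or a ball whose radius does not depend on $z_0$. Hence every ball of radius $r$ in the product has measure $\int_{\rr^k}\mu(D_{|v|})\,dv$.

Let $A\subset\rr^k\times Z$ be compact with $\diam A\le2r$, and let $A_z\subset\rr^k$ be its slice over $z$. The function $z\mapsto\LL^k(A_z)$ is upper semicontinuous. So for $a>0$ the set
\[
E_a\coloneqq\{z:\LL^k(A_z)\ge\omega_ka^k\}
\]
is compact. If $z,z'\in E_a$, the Brunn-Minkowski inequality gives $\LL^k(A_z-A_{z'})\ge\omega_k(2a)^k$. The compact set $A_z-A_{z'}$ therefore contains a vector of length at least $2a$, and so $N(2a,\sfd(z,z'))\le2r$.

If $E_a\neq\emptyset$, it follows that $b\coloneqq\frac12\diam E_a$ satisfies $N(a,b)\le r$. Thus $\mu(E_a)\le\mu(B_b(z_0))\le\mu(D_a)$. By Fubini's theorem,
\[
(\LL^k\otimes\mu)(A)=\int_{\rr^k}\mu(E_{|v|})\,dv\le\int_{\rr^k}\mu(D_{|v|})\,dv.\qedhere
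\]
\end{proof}

We end with the matching lemma of \cite{EHS}. Let $F$ be a finite set and order $\{0,1\}^F$ coordinatewise. A subset $D$ is a \emph{down-set} if $u\in D$ and $z\le u$ imply $z\in D$. We write $\#u$ for the number of non-zero coordinates of $u$. The proof below uses the determinant identity of Lindstr\"om and Wilf (see \cite{lindstrom}).

\begin{lemma}\label{lem:matching}
For every non-empty down-set $D\subset\{0,1\}^F$ there is a bijection $\pi:D\to D$ such that $u$ and $\pi(u)$ have disjoint supports for every $u\in D$.
\end{lemma}

\begin{proof}
Consider the following matrices indexed by $D\times D$. Let $M_{uv}=1$ if $u$ and $v$ have disjoint supports, and $M_{uv}=0$ otherwise. Let $T_{uz}=1$ if $z\le u$, and $T_{uz}=0$ otherwise. Let $\Sigma$ be diagonal with entries $(-1)^{\#z}$. Since $D$ is a down-set,
\[
(T\Sigma T^t)_{uv}=\sum_{z\le\min(u,v)}(-1)^{\#z}=M_{uv}.
\]
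If $D$ is listed in order of increasing $\#u$, then $T$ is triangular with unit diagonal. Hence $\det M=\pm1$. At least one term $\prod_uM_{u\pi(u)}$ in the expansion of $\det M$ is then non-zero.
\end{proof}

\section{Proof of the main theorems: an isodiametric inequality}

Let $w=(w_i)_{i\in I}$ be a countable family of positive weights such that
\begin{equation}\label{eq:weights}
\sum_{i:\,w_i\le R}w_i<\infty\quad\text{for every }R>0 .
\end{equation}
The associated \emph{weighted Hamming cube} is
\[
Y_w\coloneqq\Big\{y\in\{0,1\}^I:\ |y|\coloneqq\sum_iw_iy_i<\infty\Big\},\qquad\sfd(y,y')\coloneqq|y\oplus y'|,
\]
where $\oplus$ is coordinatewise addition modulo $2$. It is an abelian group with an invariant distance.

The subgroup $G_R\coloneqq\{y:y_i=0\text{ whenever }w_i>R\}$ contains $B_R(0)$, and it is compact by \eqref{eq:weights}. So $Y_w$ is proper and carries a Haar measure $\nu$. On each $G_R$ this is a multiple of the fair coin-tossing measure. We put
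\[
Z_w\coloneqq\rr\times Y_w,\qquad\sfd\big((t,y),(t',y')\big)\coloneqq|t-t'|+|y\oplus y'|,\qquad\mu_w\coloneqq\LL^1\otimes\nu .
\]
The map $(t,y)\mapsto(t,(w_iy_i)_{i\in I})$ is an isometry of $Z_w$ onto a closed subset of $\ell^1$.

Our main tool holds for an arbitrary choice of weights.

\begin{theorem}\label{thm:precise}
For every $w$ satisfying \eqref{eq:weights}, the space $(Z_w,\sfd,\mu_w)$ is isodiametric with profile
\[
P_w(r)=2\int_{Y_w}(r-|y|)_+\,d\nu(y).
\]
\end{theorem}

We first derive from it the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:A}, given Theorem \ref{thm:precise}]
We have $X_n=Z_w$, where $w$ consists of the numbers $2^{-i}$, $i\in\zz$, each repeated $n-1$ times.

\medskip
{\bf Proof of (i).} On $\SSS$ the number $|y|$ has binary digits $y_i$. So $y\mapsto|y|$ pushes the Haar measure of $\SSS$ to a multiple of Lebesgue measure on $[0,\infty)$. Consequently
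\[
P_w(r)=c\int_{[0,\infty)^{n-1}}(r-t_1-\dots-t_{n-1})_+\,dt=c'r^n ,
\]
and Lemma \ref{lem:hausdorff} applies.

\medskip
{\bf Proof of (ii).} On $Y_w=\SSS^{n-1}$ let $\rho(y,y')\coloneqq\max\{w_i:y_i\ne y'_i\}$, with $\rho(y,y)=0$. This is an ultrametric, and
\[
\rho\le\sfd\le2(n-1)\rho .
\]
Let $k\ge2$, $A\subset\rr^k$, and let $f=(f_1,f_2):A\to\rr\times Y_w$ be $L$-Lipschitz. We must show that $\HH^k(f(A))=0$. Since $f$ extends to $\overline A$, we may assume that $A$ is compact. Fix a bounded open set $U\supset A$ and $\eps\in(0,1)$.

Let $p$ be a Lebesgue density point of $A$. For all sufficiently small $r$, every point of $B_r(p)$ lies within distance $\eps r$ of $A$. By following a segment, we can then join $p$ to any $p'\in A\cap B_r(p)$ by a finite chain in $A$ whose steps have length at most $3\eps r$. The ultrametric inequality gives
\[
\rho(f_2(p),f_2(p'))\le3L\eps r .
\]
On the other hand, $f_1(A\cap B_r(p))$ lies in an interval of length $2Lr$. It follows that $f(A\cap B_r(p))$ is covered by at most $3/\eps$ sets of diameter at most $C\eps r$, where $C=C(n,L)$.

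By Vitali's theorem, almost all of $A$ is covered by disjoint balls of this kind, contained in $U$ and with radii $r_j<\delta$. The rest of $A$ has $\HH^k$-null image. Hence
\[
\HH^k_{C\delta}(f(A))\le\sum_j\frac3\eps(C\eps r_j)^k\le3C^k\omega_k^{-1}\,\eps^{k-1}\LL^k(U).
\]
Now let $\delta\to0$ and then $\eps\to0$.

\medskip
{\bf Proof of (iii).} Translations act transitively and isometrically on $X_n$. Doubling the real coordinate and shifting all the digits by one place gives a bijection of $X_n$ that doubles distances. Therefore $\sfb(x,r)=\sfb(0,r)=\sfb(0,2r)$, and it is enough to bound $\sfb(0,r)$ from below for $r\in[1,2]$.

If there is no such bound, there are $n$-dimensional normed spaces $V_j$ and $\delta_j$-isometries $f_j:B_1(0)\to V_j$, with $f_j(0)=0$ and $\delta_j\to0$. By John's theorem we may take $V_j=(\rr^n,\|\cdot\|_j)$ with $|\cdot|\le\|\cdot\|_j\le\sqrt n\,|\cdot|$. A subsequence of $(f_j)$ converges pointwise on a countable dense subset of $B_1(0)$. The limit $f$ satisfies
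\[
n^{-1/2}\sfd(x,x')\le|f(x)-f(x')|\le\sfd(x,x'),
\]
so it extends to a biLipschitz embedding of $B_1(0)$ into $\rr^n$. Applying (ii) to the inverse map gives $\HH^n(B_1(0))=0$, which contradicts (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $(e_l)_{l\in\zz/m\zz}$ be the standard basis of $\ell^1_m$ and define $g:\SSS\to\ell^1_m$ by
\[
g(y)\coloneqq\sum_i2^{-i}y_i\,e_{i\bmod m}.
\]
This map is $1$-Lipschitz. Take $y,y'\in\SSS$ and a residue class modulo $m$ on which they differ, and let $i$ be the least index in that class with $y_i\neq y_i'$. The class contributes $2^{-i}+T$ to $\sfd(y,y')$, where $0\le T\le2^{-i}/(2^m-1)$. It contributes at least $2^{-i}-T$ to $\|g(y)-g(y')\|_1$. Hence
\[
\|g(y)-g(y')\|_1\ge\lambda\,\sfd(y,y'),\qquad\lambda\coloneqq1-2^{1-m}.
\]
Applying $g$ to each factor $\SSS$, we obtain a $1$-Lipschitz map $G:X_n\to\ell^1_d$ whose inverse is $\lambda^{-1}$-Lipschitz. The set $E\coloneqq G(X_n)$ is closed, purely $n$-unrectifiable and of locally finite measure. Finally
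\[
\HH^n\big(E\cap B_r(G(x))\big)\ge\HH^n\big(G(B_r(x))\big)\ge\lambda^n(2r)^n.\qedhere
\]
\end{proof}

For a non-integer exponent the natural weights are powers of a number other than $2$. The profile $P_w$ is then a power of $r$ times a periodic function of $\log r$. We remove the periodic factor by taking a product with $\rr^3$, using a norm designed to average over exactly one period.

\begin{proof}[Proof of Theorem \ref{thm:B}, given Theorem \ref{thm:precise}]
Put
\[
\sigma\coloneqq s-4\ge5,\qquad\tau\coloneqq\sigma+1,\qquad q\coloneqq2^{1/\sigma},\qquad w_i\coloneqq q^{-i}\quad(i\in\zz).
\]
The shift $(y_i)_i\mapsto(y_{i+1})_i$ is an automorphism of $Y_w$ that multiplies distances by $q$. It maps $G_1$ onto $G_q$, and $G_1$ has index two in $G_q$. So it multiplies $\nu$ by $2=q^\sigma$. It follows that
\begin{equation}\label{eq:periodic}
P_w(qr)=q^\tau P_w(r)\quad\text{for every }r>0.
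\end{equation}

For $b\ge0$ define
\begin{equation}\label{eq:Phi}
\Phi(b)\coloneqq\tau\int_1^qt^{\tau-1}\mathbf 1_{\{tb\le1\}}\,dt=
\begin{cases}
q^\tau-1,&0\le b\le1/q,\\
b^{-\tau}-1,&1/q\le b\le1,\\
0,&b\ge1.
\end{cases}
\end{equation}
We claim that $\Phi^{1/3}$ is concave on $[0,1]$. It is continuous and non-increasing, and it is constant on $[0,1/q]$. So it suffices to check that $\Phi\Phi''\le\frac23(\Phi')^2$ on $(1/q,1)$. On that interval
\[
b^\tau\ge q^{-\tau}=2^{-1-1/\sigma}\ge2^{-6/5}>\tfrac37,
\]
where the last inequality amounts to $7^5>2^6\cdot3^5$. Since $\tau\ge6$, we get
\[
\frac{\Phi\Phi''}{(\Phi')^2}=(1-b^\tau)\Big(1+\frac1\tau\Big)\le\frac47\cdot\frac76=\frac23,
\]
which proves the claim.

By the claim, the set $\{(a,b):|b|\le1,\ |a|\le\Phi(|b|)^{1/3}\}$ is the unit ball of a norm $N$ on $\rr^2$ that is even in each coordinate. Let $X\coloneqq\rr^3\times Z_w$, with the distance and measure of Lemma \ref{lem:product}. It is isometric to a closed subset of $\rr^3\times\ell^1$ with the norm $N(|v|,\|\xi\|_1)$.

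By Theorem \ref{thm:precise} and Lemma \ref{lem:product}, $X$ is isodiametric. We compute its profile $P$ by slicing over $Z_w$ and using \eqref{eq:Phi}:
\begin{align*}
P(r)&=\omega_3r^3\int_{Z_w}\Phi\big(\sfd(z,0)/r\big)\,d\mu_w(z)
=\omega_3\tau r^3\int_1^qt^{\tau-1}P_w(r/t)\,dt\\
&=\omega_3\tau\,r^{3+\tau}\int_{r/q}^{r}\frac{P_w(u)}{u^\tau}\,\frac{du}u .
\end{align*}
By \eqref{eq:periodic}, the last integral is a positive constant independent of $r$. Since $3+\tau=s$, Lemma \ref{lem:hausdorff} gives the conclusion.
\end{proof}

It remains to prove Theorem \ref{thm:precise}. We think of a subset of $Z_w$ as a family of intervals indexed by the cube. A bound on the diameter controls the sum of the lengths of any two intervals, and the measure is the sum of all the lengths. It is therefore enough to pair up the intervals suitably, and this is where the real factor is used. We do it first on a finite cube.

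\begin{prop}\label{prop:finite}
Let $F$ be a finite set with positive weights $(w_i)_{i\in F}$, and let $r>0$. Suppose that $h:\{0,1\}^F\to[-\infty,\infty)$ satisfies
\begin{equation}\label{eq:adm}
h(u)+h(v)+|u\oplus v|\le2r\quad\text{for all }u,v\in\{0,1\}^F.
\end{equation}
Then $\sum_uh(u)_+\le\sum_u(r-|u|)_+$.
\end{prop}

\begin{proof}
{\bf Step 1: compression preserves \eqref{eq:adm}.} Fix $j\in F$. For $u$ with $u_j=0$, let $\bar u$ be obtained from $u$ by changing the $j$-th coordinate to $1$, and put
\[
h^j(u)\coloneqq\max\{h(u),h(\bar u)\},\qquad h^j(\bar u)\coloneqq\min\{h(u),h(\bar u)\}.
\]
The function $h^j$ is obtained from $h$ by permuting its values.

Let $u_j=v_j=0$, where $u=v$ is allowed, and put $\delta\coloneqq|u\oplus v|$. Each point of $\{u,\bar u\}$ is at distance at least $\delta$ from each point of $\{v,\bar v\}$. Hence
\[
h^j(\bar u)+h^j(\bar v)+\delta\le h^j(u)+h^j(v)+\delta\le2r ,
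\]
which is \eqref{eq:adm} for $h^j$ and the pairs $(u,v)$ and $(\bar u,\bar v)$.

For the pair $(u,\bar v)$, choose $u'\in\{u,\bar u\}$ with $h(u')=h^j(u)$. Let $v'$ be the point of $\{v,\bar v\}$ whose $j$-th coordinate differs from that of $u'$. Then $h(v')\ge h^j(\bar v)$ and $|u'\oplus v'|=\delta+w_j=|u\oplus\bar v|$. Therefore
\[
h^j(u)+h^j(\bar v)+|u\oplus\bar v|\le h(u')+h(v')+|u'\oplus v'|\le2r .
\]
The pair $(\bar u,v)$ is symmetric. So $h^j$ satisfies \eqref{eq:adm}.

\medskip
{\bf Step 2: reduction to a down-set.} Permuting the values of $h$ does not change $\sum_uh(u)_+$. Among the finitely many such rearrangements that satisfy \eqref{eq:adm}, choose one that minimizes $\sum_{u\in D}\#u$, where $D$ is the set on which it is positive. We call it $h$ again.

Then $D$ is a down-set. Otherwise there would be $j$, and $u$ with $u_j=0$, such that $\bar u\in D$ and $u\notin D$. Passing to $h^j$ would then strictly decrease the sum.

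\medskip
{\bf Step 3: matching.} We may assume $D\ne\emptyset$. Let $\pi$ be given by Lemma \ref{lem:matching}. Since $u$ and $\pi(u)$ have disjoint supports, $|u\oplus\pi(u)|=|u|+|\pi(u)|$. Summing \eqref{eq:adm} over the pairs $(u,\pi(u))$, we find
\[
2\sum_{u\in D}h(u)\le\sum_{u\in D}\big(2r-|u|-|\pi(u)|\big)=2\sum_{u\in D}(r-|u|)\le2\sum_{u}(r-|u|)_+ .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
By invariance and Fubini's theorem, every ball of radius $r$ has measure $P_w(r)$. The function $P_w$ is continuous.

Let $A\subset Z_w$ be compact and non-empty, with $\diam A\le2r$. Points have measure zero, so we may assume $r>0$. After a translation we have $0\in A$, and then $A\subset\rr\times G_{2r}$. Given $\eps>0$, use \eqref{eq:weights} to choose a finite subset $F$ of $J\coloneqq\{i:w_i\le2r\}$ such that $\sum_{i\in J\setminus F}w_i\le\eps$. The cylinders
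\[
C_u\coloneqq\{y\in G_{2r}:y|_F=u\},\qquad u\in\{0,1\}^F,
\]
partition $G_{2r}$, and they all have the same measure $\kappa$. Let $A_u$ be the projection of $A\cap(\rr\times C_u)$ to $\rr$. Put $h(u)\coloneqq\frac12\diam A_u$ if $A_u\ne\emptyset$, and $h(u)\coloneqq-\infty$ otherwise.

We check \eqref{eq:adm}. Suppose that $A_u$ and $A_v$ are non-empty. Points of $C_u$ and $C_v$ are at distance at least $|u\oplus v|$. So $|t-t'|\le2r-|u\oplus v|$ for all $t\in A_u$ and $t'\in A_v$. Consequently
\[
2h(u)+2h(v)=(\sup A_u-\inf A_v)+(\sup A_v-\inf A_u)\le2\big(2r-|u\oplus v|\big),
\]
as required.

We now apply Proposition \ref{prop:finite}. Since $|y|\le|u|+\eps$ on $C_u$, we obtain
\[
\mu_w(A)\le2\kappa\sum_uh(u)_+\le2\kappa\sum_u(r-|u|)_+\le2\int_{Y_w}(r+\eps-|y|)_+\,d\nu(y)=P_w(r+\eps).
\]
Letting $\eps\to0$ completes the proof.
\end{proof}

\section{A converse: density one in uniformly convex spaces}

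In this section we prove Theorem \ref{thm:C}. We start with the exact case.

\begin{prop}\label{prop:linear}
Let $X$ be a proper subset, in the metric sense, of a strictly convex Banach space, with $0\in X$. Suppose that $(X,\mu)$ is isodiametric with profile $(2r)^s$, where $s>0$. Then $s$ is an integer and $X$ is a linear subspace of dimension $s$.
\end{prop}

\begin{proof}
We first show that $2x-z\in X$ for all $x,z\in X$. Suppose this fails, and put $r\coloneqq\|x-z\|>0$. By strict convexity, $2x-z$ is the only point of the ambient ball $B_r(x)$ at distance $2r$ from $z$. By compactness there is then $\eps>0$ such that
\[
\|y-z\|\le2r-3\eps\quad\text{for all }y\in X\cap B_r(x).
\]
Taking $y=x$ shows that $3\eps\le r$. The balls $B_{r-\eps}(x)$ and $B_{\eps/2}(z)$ of $X$ are disjoint, and their union has diameter at most $2r-2\eps$. But its measure exceeds $(2r-2\eps)^s$, which is a contradiction.

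Let $H\coloneqq\{v:X+v=X\}$. This is a closed subgroup contained in $X$. The composition of the reflections through $0$ and through $x\in X$ is the translation by $2x$, so $2X\subset H$. Let $W$ be the largest linear subspace contained in $H$. It is finite-dimensional because bounded subsets of $X$ are precompact.

We claim that $H\setminus W$ is at positive distance from $W$. If not, there are $v_j\in H$ with $\|v_j\|=\dist(v_j,W)=\delta_j>0$ and $\delta_j\to0$. Along a subsequence, the points $\lfloor1/\delta_j\rfloor v_j\in H$ converge to a vector $e$ with $\dist(e,W)=1$. Then $te=\lim_j\lfloor t/\delta_j\rfloor v_j\in H$ for every $t\in\rr$. This contradicts the maximality of $W$.

Since $2X\subset H$, the claim shows that $X$ and $W$ agree near $0$. By Lemma \ref{lem:hausdorff}, $\HH^s(W\cap B_r(0))=(2r)^s$ for small $r$. So $s=\dim W$, and by dilation the same identity holds for every $r$. The relatively open set $X\setminus W$ therefore has measure zero, and it must be empty.
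\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use two standard facts, valid for any Borel set $E$ of finite $\HH^s$-measure in a metric space \cite[2.10.18, 2.10.19]{federer}.
\begin{enumerate}
\item[(a)] For a.e.\ $x\in E$, the upper limit of $\HH^s(E\cap A)/(\diam A)^s$, over closed sets $A\ni x$ with $0<\diam A\to0$, is at most $1$.
\item[(b)] If $K\subset E$ is Borel, then $\HH^s((E\setminus K)\cap B_r(x))=o(r^s)$ for a.e.\ $x\in K$.
\end{enumerate}
By Egorov's theorem, almost all of $E$ is covered by countably many compact sets $K\subset E$ of positive measure on which both (a) and the limit $\theta^s_E(x,r)\to1$ hold uniformly. Fix such a set $K$, a point $x\in K$ as in (b), and a sequence $r_j\to0$. Put
\[
K_j\coloneqq r_j^{-1}(K-x),\qquad\mu_j\coloneqq\HH^s|_{K_j}.
\]
For fixed $R,t>0$ we have $\mu_j(B_t(y))\to(2t)^s$, uniformly for $y\in K_j\cap B_R(0)$. Moreover $\mu_j(A)\le(1+o(1))(2t)^s$, uniformly for closed $A\subset K_j$ with $\diam A\le2t$.

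By Gromov's compactness theorem, a subsequence of $(K_j,\mu_j,0)$ converges in the pointed measured Gromov-Hausdorff sense to a proper space $(X,\mu,0)$. The two estimates above pass to the limit, so $X$ is isodiametric with profile $(2r)^s$. As a metric space, $X$ is an ultralimit of the sets $K_j$. It is therefore a subset of an ultrapower of the ambient Banach space, and this ultrapower is again uniformly convex.

By Proposition \ref{prop:linear}, $s=n$ is an integer and $X$ is an $n$-dimensional normed space. The sequence $r_j$ was arbitrary, so the numbers $\sfa(x,r)$ of the space $K$ tend to zero as $r\to0$. By (b), $K$ has density one at $x$. Theorem \ref{thm:bate} now shows that $K$ is $n$-rectifiable, and hence so is $E$.
\end{proof}

\end{document}
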